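# Effective equidistribution in quotients of SL₂(ℚₚ) × SL₂(ℚₚ) without arithmeticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove effective equidistribution of expanding unipotent orbits of the diagonal subgroup in every non-arithmetic lattice quotient of $\mathrm{SL}_2(\mathbb Q_p)\times \mathrm{SL}_2(\mathbb Q_p)$, for every prime $p$. The only obstruction is a finite set of periodic orbits. The rate is polynomial for all lattices with algebraic traces, and for all lattices outside a subset of the moduli space of Hausdorff dimension zero.

## 1. Introduction

Let $p$ be any prime, $S=\mathrm{SL}_2(\mathbb Q_p)$ and $G=S\times S$. Let $\Gamma<G$ be a lattice and $X=G/\Gamma$, with its invariant probability measure. The group $S$ acts on the compact space $X$ through the diagonal subgroup $H$. An $H$-orbit is *periodic* if its stabilizers are lattices in $H$.

Let $K=\mathrm{SL}_2(\mathbb Z_p)$, let $K_m$ be its principal congruence subgroup of level $p^m$, and let $G_m=K_m\times K_m$. We use the ultrametric $d\le1$ on $X$ whose balls of radius $p^{-m}$, $m\geq1$, are the $G_m$-orbits. The norm $\|f\|_{\rm Lip}$ is the sup norm plus the Lipschitz constant. Put

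$$a_n=\begin{pmatrix}p^{-n}&0\\0&p^n\end{pmatrix},\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad A_nf(x)=\int_{\mathbb Z_p}f(a_nu_rx)\,dr .$$

### Previous results

For $p>3$ and **arithmetic** $\Gamma$, Lin [Lin] proved the following analogue of a theorem of Lindenstrauss and Mohammadi [LM]. For $0<\delta<1/2$ and large $N$, either the upper triangular elements of $H$ of norm at most $p^{AN}$ move $x$ to an $O(p^{-\kappa\delta N})$-dense set, or $x$ is within $O(p^{-N})$ of a periodic orbit of volume at most $p^{\delta N}$.

Lindenstrauss, Mohammadi and Yang [LMY], building on [LMW, LMWY], have since sketched a proof of polynomial equidistribution for the $S$-arithmetic quotients of products of $\mathrm{SL}_2$ factors. That theorem also assumes arithmeticity.

For non-arithmetic lattices, the results I know of are archimedean. The non-arithmetic theorem in [LMW] allows an extra obstruction, namely non-periodic points with Zariski dense stabilizer. Solan [So] proved a critical exponent gap for such stabilizers in $\mathrm{SL}_2(\mathbb C)/\Gamma$ and announced polynomial equidistribution there. These results concern lattices with algebraic traces.

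### New results

By Margulis's arithmeticity theorem [Ma, Ch. IX], a non-arithmetic lattice in $G$ is reducible. It therefore contains, with finite index, a product $\Gamma_1\times\Gamma_2$ of torsion-free lattices in $S$, at least one of them non-arithmetic. Such lattices in $S$ are cocompact free groups, and they remain lattices under small deformations [Lu].

Let $\mathcal T_d$ be the set of tuples $(s_1,\dots,s_d)\in S^d$ that freely generate a lattice, normalized as follows:

* $s_1=\operatorname{diag}(\lambda,\lambda^{-1})$ with $|\lambda|_p>1$;
* $(s_2)_{12}$ lies in a fixed set of integer representatives for $\mathbb Q_p^\times/(\mathbb Q_p^\times)^2$.

Every free generating tuple of a lattice is conjugate in $S$ to exactly one such tuple. When nonempty, $\mathcal T_d$ is a $p$-adic manifold of dimension $3d-3$. Only countably many of its points are arithmetic.

**Theorem 1.** *Let $\Gamma<G$ be any non-arithmetic lattice. Let $Y$ be the union of the finitely many periodic $H$-orbits, with $d(x,Y)=1$ if $Y=\emptyset$. There are $\theta\ge1$ and $C,\kappa>0$ such that, for all Lipschitz $f$ and all $x\in X$, $n\ge0$ with $T:=p^{2n}d(x,Y)\ge1$,*

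$$\Big|A_nf(x)-\int_Xf\Big|\le C\,\|f\|_{\rm Lip}\,\exp\big(-\kappa(\ln T)^{1/\theta}\big).$$

*One can take $\theta=1$, so that the error is $C\|f\|_{\rm Lip}T^{-\kappa}$, in each of the following cases.*

1. *Both components of every element of $\Gamma$ have algebraic trace.*
2. *$\Gamma$ contains a conjugate of the lattice given by a point of $(\mathcal T_{d_1}\times\mathcal T_{d_2})\setminus\mathcal E$, where $\mathcal E$ is a certain set of Hausdorff dimension zero.*

The parameter $T$ is the natural one: if $T<1$, the whole orbit piece stays within distance $T$ of $Y$.

**Corollary 2.** *There is $A>0$ such that for all $x\in X$ and $N\ge1$, either $d(x,Y)\le p^{-N}$, or $\{a_nu_rx:r\in\mathbb Z_p\}$ is $p^{-N}$-dense for $n=\lceil AN^\theta\rceil$.*

To see this, apply Theorem 1 to indicator functions of balls of radius $p^{-N}$. They have Lipschitz norm $O(p^N)$ and integral $\gg p^{-6N}$.

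For $\theta=1$, Corollary 2 is Lin's dichotomy, with no loss $\delta$ and with periodic orbits of bounded volume. So the arithmeticity hypothesis in Lin's theorem can be deleted, except possibly on a zero-dimensional set of transcendental lattices.

Applying Theorem 1 to $a_{-n}x$ gives an effective form of Ratner's disjointness theorem.

**Corollary 3.** *Suppose $\Gamma=\Gamma_1\times\Gamma_2$ is non-arithmetic and no conjugate of $\Gamma_2$ is commensurable with $\Gamma_1$. Then, uniformly over all $x\in X$,*
$$p^{-2n}\int_{|r|\le p^{2n}}f(u_rx)\,dr=\int_Xf+O\big(\|f\|_{\rm Lip}\,e^{-\kappa n^{1/\theta}}\big).$$

I do not know whether $\mathcal E$ can be taken empty. As in [So], the constants come from a compactness argument and are not explicit.

### Method and credits

Sections 3 and 4 reduce Theorem 1 to a bound on near returns. They follow the scheme of [LM, LMW]. The dimension increment is an elementary form of the multislicing method of Bénard and He [BH], with a Kaufman-type averaging argument supplying the gain.

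The main new part is the replacement of the arithmetic closing lemma, in Sections 5 and 6. We show that a random walk on a non-periodic orbit has positive drift when measured in an auxiliary representation of $\Gamma$, whereas near returns make no progress. The use of another place of the trace field comes from Margulis's arithmeticity argument, as in [BFMS, So].

For transcendental lattices we use two further kinds of auxiliary representation. Algebraic specializations are controlled by almost laws, as in the proof by Chen, Hurtado and Lee [CHL] of Breuillard's height gap theorem. Infinitesimal deformations give a zero-dimensional exceptional set, in the spirit of [Ho].

## 2. Preliminaries

We write $\log=\log_p$ and $\|\cdot\|$ for the maximum of the absolute values of the entries. Positive constants $c,C$ may change from line to line and may depend on $\Gamma$.

Theorem 1 descends from finite covers. We may therefore assume that $\Gamma=\Gamma_1\times\Gamma_2$ is given by a point $\rho\in\mathcal T_{d_1}\times\mathcal T_{d_2}$, with $\Gamma_1$ non-arithmetic. Every nontrivial $\gamma\in\Gamma_i$ has $|\operatorname{tr}\gamma|_p>1$.

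Let $X_i=S/\Gamma_i$, metrized by the $K_m$-orbits. The group $K$ acts freely on $X_i$ with finitely many orbits, and $d(kx,x)=\|k-1\|$ for $k\in K$. Also $d(hx,hy)\le\|h\|^2d(x,y)$. The identity $a_tu_ra_nu_{r'}=a_{t+n}u_{p^{2n}r+r'}$ gives $A_{n+t}=A_nA_t$.

We use the standard decay of matrix coefficients. There is $\beta\in(0,1)$ such that for $K_s$-invariant $\varphi,\psi\in L^2(X_i)$ of mean zero,
$$|\langle h\varphi,\psi\rangle|\ll p^{3s}\|h\|^{-\beta}\|\varphi\|_2\|\psi\|_2. \tag{2.1}$$
For the tempered part see [CHH]. The rest consists of finitely many spherical complementary series, since $K\backslash X_i$ is finite.

**Expansion.** For $w\in\mathfrak{sl}_2(\mathbb Q_p)$, the $12$, $11$ and $21$ entries of $\operatorname{Ad}(u_r)w$ are
$$\xi_r(w)=w_{12}-2w_{11}r-w_{21}r^2,\qquad \zeta_r(w)=w_{11}+w_{21}r,\qquad w_{21}.$$
Lagrange interpolation applied to $\xi_r(w)$ gives, for $w\neq0$,
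$$\big|\{r\in\mathbb Z_p:\|\operatorname{Ad}(a_nu_r)w\|\le\delta p^{2n}\|w\|\}\big|\ll\delta^{1/2}. \tag{2.2}$$
For $k\in K_2$, the traceless matrix $w=k-k^{-1}$ has norm $|2|_p\|k-1\|$. So if $k\ne 1$ and $hkh^{-1}$ both lie in $K_2$, then
$$\|hkh^{-1}-1\|/\|k-1\|=\|\operatorname{Ad}(h)w\|/\|w\|. \tag{2.3}$$

By (2.2) and (2.3), for a suitable fixed $n$, averaging over $a_nu_r$ takes the function $d(x,y)^{-1/4}$ on $X_2\times X_2$ to at most $p^{-1}d(x,y)^{-1/4}+C$. Iterating,
$$\int d(a_tu_rx,a_tu_ry)^{-1/4}dr\ll1+p^{-ct}d(x,y)^{-1/4}. \tag{2.4}$$

**The random walk.** Let $\mu$ be normalized Haar measure on $\{h\in S:\|h\|\le p\}$, and let $\mu_n=\mu^{*n}$. This measure is symmetric and bi-$K$-invariant, with support $\{\|h\|\le p^n\}$.

The quantity $\log\|h\|$ performs a lazy nearest-neighbour walk on $\mathbb Z_{\ge0}$. Away from $0$, an upward step is $p^2$ times as likely as a downward step. Together with (2.2), this gives
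$$\inf_{w\ne0}\int\log\frac{\|\operatorname{Ad}(h)w\|}{\|w\|}\,d\mu_n(h)\longrightarrow\infty. \tag{2.5}$$
The walk hits level $n$ before time $Cn$ with probability at least $1/2$. Hence
$$\mu_{n'}(Ka_nK)\gg1/n\quad\text{for some }n'\in[n,Cn]. \tag{2.6}$$

**Periodic orbits.** The orbit of $(x_1\Gamma_1,x_2\Gamma_2)$ is determined by $\Gamma_1g\Gamma_2$, where $g=x_1^{-1}x_2$. It is periodic exactly when $\Gamma_1$ and $g\Gamma_2g^{-1}$ are commensurable. By Margulis's commensurator theorem [Ma, Ch. IX], the non-arithmetic lattice $\Gamma_1$ has finite index in its commensurator. So there are finitely many periodic orbits, and $Y$ is a finite union of $K$-orbits.

Put $D(x)=-\log d(x,Y)$. This function is $K$-invariant, and $|D(hx)-D(x)|\le2\log\|h\|$ for $x\notin Y$.

If $d(x,Y)<1$, the distance is attained in the fibre $\{x_1\}\times X_2$ through $x$, because $Y$ is $K$-invariant. The points of $Y$ in a fibre are uniformly separated. So by (2.3) there is $L_0$ such that, for $x\notin Y$ and some $w=w(x)\ne0$,
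$$D(hx)=D(x)-\log\frac{\|\operatorname{Ad}(h)w\|}{\|w\|}\qquad\text{whenever }D(x)\ge L_0+2\log\|h\|. \tag{2.7}$$

## 3. From small dimension to equidistribution

In this section $\nu$ is a measure on $X_2$ of mass at most $1$.

**Proposition 3.1.** *There are $C,c>0$ with the following property. Let $M\ge R\ge1$, and suppose $\nu(K_My)\le p^{-R}$ for all $y$. Let $f$ be $G_s$-invariant, with $s\ge1$ and $|f|\le1$. Then for $t\ge CM$ and $x_1\in X_1$,*
$$\Big|\int A_tf(x_1,y)\,d\nu(y)-\nu(X_2)\int f\Big|\le Cp^{5s-cR}.$$

Put $b_\nu(\alpha,j)=\nu\{x:\nu(K_jx)>p^{-3\alpha j}\}$.

**Lemma 3.2.** *Let $0<\alpha<1$, $\alpha_*=\min(\alpha,1-\alpha)$ and $\alpha'=\alpha+\alpha_*/60$. There is $c>0$ such that, for all $\nu$ and $m\ge1$, with $t=\lfloor m/8\rfloor$,*
$$\int b_{a_tu_r\nu}(\alpha',m)\,dr\ll_\alpha p^{-cm}+\sum_{|j-m|\le2t}b_\nu(\alpha,j).$$

*Proof.* We may assume $m$ is large. Suppose first that
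$$\nu(K_jx)\le p^{-3\alpha j}\quad\text{for all $x$ and all }|j-m|\le2t. \tag{3.1}$$

The map $k\mapsto k-1$ identifies $K_{m-2t}/K_{m+2t}$ with the additive group $p^{m-2t}\mathfrak{sl}_2(\mathbb Z_p)/p^{m+2t}\mathfrak{sl}_2(\mathbb Z_p)$. For $m+2t\ge i\ge j\ge l\ge m-2t$, let $B_r(i,j,l)$ be the subgroup of $K_{m-2t}$ defined by
$$\xi_r(w)\in p^i\mathbb Z_p,\qquad\zeta_r(w)\in p^j\mathbb Z_p,\qquad w_{21}\in p^l\mathbb Z_p.$$
Then $B_r(j,j,j)=K_j$, and $(a_tu_r)^{-1}K_m(a_tu_r)=B_r(m+2t,m,m-2t)$.

For a subgroup $B$ put $I(B)(x)=-\log\nu(Bx)$. Abbreviate $I_r(i,j,l)=I(B_r(i,j,l))$ and $e(j)=I(K_j)$.

Write $U\gtrsim V$ if, for every $\eta>0$, the inequality $U\ge V-\eta m$ fails on a set of measure $O(p^{-cm})$, with constants depending only on $\eta$ and $p$. Here $x$ is measured by $\nu$, and the parameters $r$ by Haar measure. We use two facts.

* If $B'\subset B$ has index $q$, then $\int p^{I(B')-I(B)}d\nu\le q$.
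* If $B_1,B_2\subset B$, then
$$I(B_1)+I(B_2)\gtrsim I(B_1\cap B_2)+I(B). \tag{3.2}$$

The first is immediate. For the second, the integral of $p^{I(B_1\cap B_2)+I(B)-I(B_1)-I(B_2)}$ is at most $\sum_O\sum_{O_1,O_2\subset O}\nu(O_1)\nu(O_2)/\nu(O)\le1$. Here $O,O_1,O_2$ run over orbits of $B,B_1,B_2$. Now apply Markov's inequality.

*Step 1: no loss of dimension.* We claim that
$$3I_r(i,j,j)\gtrsim e(i)+2e(j),\qquad3I_r(j,j,l)\gtrsim2e(j)+e(l). \tag{3.3}$$
Take independent $r_1,r_2,r_3$. Outside probability $O(p^{-\eta m})$, they are pairwise at least $p^{-\eta m}$ apart.

By the Vandermonde determinant, $\bigcap_kB_{r_k}(i,j,j)$ then contains $K_i$ with index $O(p^{3\eta m})$. The two facts give $\sum_kI_{r_k}(i,j,j)\gtrsim e(i)+2e(j)$.

The group $B_k=B_{r_k}(j,j,l)$ is generated modulo $K_j$ by $(w_{11},w_{12},w_{21})=p^l(-r_k,-r_k^2,1)$. So $B_1\cap B_2$ and $B_1B_2\cap B_3$ contain $K_j$ with index $O(p^{3\eta m})$. Hence
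$$I(B_1)+I(B_2)+I(B_3)\gtrsim e(j)+I(B_1B_2)+I(B_3)\gtrsim2e(j)+e(l).$$

If one of the inequalities (3.3) fails by $\eta m$ at $x$ for a set of $r$ of measure $q(x)$, then the corresponding summed inequality fails by $\eta m$ with probability at least $q(x)^3$. Hölder's inequality now proves (3.3).

By (3.2) we have $I_r(i,j,l)+e(j)\gtrsim I_r(i,j,j)+I_r(j,j,l)$. Therefore
$$I_r(i,j,l)\gtrsim I_r(i,j,j)+\frac{e(l)-e(j)}3\gtrsim\frac{e(i)+e(j)+e(l)}3\ge\alpha(i+j+l). \tag{3.4}$$

*Step 2: a gain.* For $0\le v\le t$ put $C_r(v)=B_r(m+t+v,m+v,m)$. The identities
$$\xi_{r+s}=\xi_r-2s\zeta_r-s^2w_{21},\qquad\zeta_{r+s}=\zeta_r+sw_{21}$$
show that $C_r(v)$ depends only on $r$ modulo $p^t$.

Fix a class $r_0+p^t\mathbb Z_p$. Suppose $w\in B_r(m+2t,m,m)$ for some $r$ in this class, and let $v=\min(t,\operatorname{ord}_p\zeta_r(w)-m)$. Then $w\in C_{r_0}(v)$. If $r+s$ is another such parameter for $w$, then $2s\zeta_r(w)\in p^{m+2t}\mathbb Z_p$. These parameters therefore occupy a proportion at most $2p^{v-t}$ of the class.

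It follows that the average of $\nu(B_r(m+2t,m,m)x)$ over the class is at most
$$2\sum_{v=0}^tp^{v-t}\nu(C_{r_0}(v)x).$$
By (3.4), $I(C_{r_0}(v))\gtrsim\alpha(3m+t+2v)$, simultaneously for all $v$. Since $\min_v(t-v+2\alpha v)=(\alpha+\alpha_*)t$, Markov's inequality gives
$$I_r(m+2t,m,m)\gtrsim\alpha(3m+2t)+\alpha_*t. \tag{3.5}$$

*Step 3: combining the bounds.* In the first inequality of (3.4), bound $I_r(m+2t,m,m)$ by the mean of its lower bounds (3.3) and (3.5). The terms $e(m)$ cancel, leaving
$$I_r(m+2t,m,m-2t)\gtrsim\frac{\alpha(3m+2t)+\alpha_*t}2+\frac{e(m+2t)}6+\frac{e(m-2t)}3\ge3\alpha m+\frac{\alpha_*t}2.$$
Thus, on average over $r$, the $K_m$-orbits of $a_tu_r\nu$-mass greater than $\frac12p^{-3\alpha'm}$ have total mass $O(p^{-cm})$.

For general $\nu$, write $\nu=\nu'+\nu''$, where $\nu''$ is the restriction to the union of the sets defining the $b_\nu(\alpha,j)$. Then $\nu'$ satisfies (3.1). On every orbit, one of the two summands carries at least half of the mass. The lemma follows. ∎

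*Proof of Proposition 3.1.* We claim that for every $\alpha\in(0,1)$ there are $C,c>0$ such that
$$\int b_{a_tu_r\nu}(\alpha,m)\,dr\le Cp^{-cm}\qquad(1\le m\le R/C,\ t\ge CM). \tag{3.6}$$
Pairs at distance at most $p^{-M}$ have $\nu\otimes\nu$-mass at most $p^{-R}$. By (2.4), any other pair is moved to distance at most $p^{-m}$ with probability $O(p^{-m/4})$. Markov's inequality gives (3.6) for $\alpha=1/24$. Lemma 3.2 passes from $\alpha$ to $\alpha'$, and its iterates tend to $1$. This proves the claim.

Next, note that
$$A_t\text{ preserves invariance under }K_s\subset S. \tag{3.7}$$
Indeed, the group $J=K_s\{u_r:r\in\mathbb Z_p\}$ is the product of the lower triangular part $J^-$ of $K_s$ with $\{u_r:r\in\mathbb Z_p\}$, and $a_tJ^-a_{-t}\subset K_s$. So $A_tf(x)=\int_Jf(a_tjx)\,dj$.

Choose $\alpha$ with $3(1-\alpha)\le\beta/4$. Put $m=\lfloor R/C\rfloor$ and $t'=\lfloor m/4\rfloor$. We may assume $s\le m/2$, since otherwise the assertion is trivial. Apply (3.6) at time $t-t'$ and discard the heavy balls. It remains to treat $A_{t'}f$ against a measure $\nu$ with $\nu(K_my)\le p^{-3\alpha m}$ for all $y$.

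The function $A_{t'}f(x_1,\cdot)$ is $K_m$-invariant. So we may replace $\nu$ by a density $\varphi$ with $\|\varphi\|_2^2\ll p^{3(1-\alpha)m}\le p^{\beta m/4}$.

Write $f=f_0+f_1$, where $f_0(x_1)=\int f(x_1,y)\,dy$. By (3.7), $A_{t'}f_0(x_1)$ equals its average over $K_sx_1$. By (2.1), it is therefore $\int f+O(p^{5s-\beta t'})$.

The function $f_1$ has mean zero on every fibre. Expanding the square and using (2.1),
$$\|A_{t'}f_1(x_1,\cdot)\|_2^2\ll p^{3s}\iint\big(p^{2t'}|r-r'|_p\big)^{-\beta}dr\,dr'\ll p^{3s-\beta m/2}.$$
Cauchy–Schwarz against $\varphi$ finishes the proof. ∎

## 4. Reduction to near returns

Let $\mathcal R(x,m)=\{h\in S:hx\in KG_mx\}$. We say that **NR($\theta$)** holds if there are $C,c>0$ such that
$$\mu_n(\mathcal R(x,m))\le Cp^{-cn}\quad\text{whenever }x\notin Y,\quad m>D(x),\quad m\ge Cn^\theta.$$

**Proposition 4.1.** *NR($\theta$) implies the estimate of Theorem 1 with the same $\theta$.*

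*Proof.* Fix $x\notin Y$, $y\in X$ and $m>2n$. Let $E=\{h:\|h\|\le p^n,\ hx\in KG_my\}$. We first show that
$$\mu_n(E)^2\le\mu_{2n}(\mathcal R(x,m-2n)). \tag{4.1}$$
Fix $h_0\in E$. In each coset $Kh\subset E$ choose a representative with $hx\in G_mh_0x$. Then $Kh^{-1}h_0\subset\mathcal R(x,m-2n)$.

The cosets $Kh^{-1}$ so obtained are distinct. To see this, lift the first coordinate of $x$ to $x_1\in S$, and write $hx_1\in K_mh_0x_1\gamma$ with $\gamma\in\Gamma_1$. Then $Kh^{-1}h_0x_1=Kx_1\gamma^{-1}$. By freeness $Kh^{-1}$ determines $\gamma$, and $\gamma$ determines $Kh$. Since $\mu_n(Kh^{-1})=\mu_n(Kh)$, integrating over $h_0$ proves (4.1).

Let $\lambda_l$ be the law of $a_lu_rx$. The coset $Ka_lu_r$ is uniformly distributed on at least half of the cosets in $Ka_lK$. So (2.6), (4.1) and NR($\theta$) give, for large $l$ and all $y$,
$$\lambda_l(KG_My)\le p^{-cl},\qquad M=\lceil C(l^\theta+D(x))\rceil.$$

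Let $\|f\|_{\rm Lip}\le1$, $R\ge1$ and $s=\lceil R\rceil$. At a cost $O(p^{-R})$ we may take $f$ to be $G_s$-invariant. By (3.7), moving a point by an element of the diagonal $K_s$ does not change $A_tf$. We can thus move $\lambda_l$ onto $O(p^{3s})$ fibres $\{x_1\}\times X_2$. Each resulting fibre measure gives mass at most $p^{-cl}$ to every $K_M$-orbit.

By Proposition 3.1, $A_{l+t}f(x)=\int f+O(p^{8s-cl})$ for $t\ge CM$. Taking $l$ to be a large multiple of $s$, we obtain
$$\Big|A_nf(x)-\int f\Big|\ll p^{-R}\qquad\text{for }n\ge C(R^\theta+D(x)). \tag{4.2}$$

Finally, let $t=\max(0,\lfloor(D(x)-L_0)/2\rfloor)$. By (2.2) and (2.7), $D(a_tu_rx)\le2R+L_0+2$ outside a set of $r$ of measure $O(p^{-R})$. Also $n-t\ge\frac12\log T$. For large $T$, apply (4.2) at the points $a_tu_rx$, with time $n-t$ and $R=c(\log T)^{1/\theta}$. For bounded $T$ there is nothing to prove. ∎

## 5. Drift in an auxiliary representation

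### Definitions

Let $\mathcal V$ be the affine scheme over $\mathbb Z$ of pairs of tuples in $\mathrm{SL}_2$, of lengths $d_1$ and $d_2$, in which each $s_1$ is diagonal and each $(s_2)_{12}$ has the same integer value as for $\rho$. Its coordinates are the matrix entries. It is smooth over $\mathbb Q$. A point $\pi\in\mathcal V(\mathbb A)$ over a ring $\mathbb A$ is a pair of homomorphisms $\pi_i:\Gamma_i\to\mathrm{SL}_2(\mathbb A)$. Put
$$W_0(\pi)=\prod_{i=1,2}\big(\operatorname{tr}\pi_i([s_1^2,s_2^2])-2\big).$$
Then $W_0(\rho)\ne0$.

A point $\pi$ over a valued field $k$ is *standard* if
$$\operatorname{tr}\pi_i(\gamma)=\chi_i(\gamma)\,\sigma(\operatorname{tr}\gamma)\qquad(\gamma\in\Gamma_i,\ i=1,2)$$
for some characters $\chi_i:\Gamma_i\to\{\pm1\}$ and some embedding $\sigma:\mathbb Q_p\to k$ with $|\sigma(\cdot)|=|\cdot|_p^s$, $s>0$.

We call $\pi$ *admissible* if it is of one of the following two types.

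* **Field type.** $\mathbb A=k$ is a complete algebraically closed valued field, possibly archimedean. Moreover $W_0(\pi)\ne0$, at least one $\pi_i(\Gamma_i)$ is unbounded, and $\pi$ is not standard.
* **Infinitesimal type.** $\mathbb A=\mathbb Q_p[\varepsilon]/(\varepsilon^2)$ with the maximum norm, and $\pi=\rho+\varepsilon v$ for a unit vector $v\in T_\rho\mathcal V$.

In field type, an unbounded $\pi_i$ is *non-elementary*: its image contains two hyperbolic matrices with no common eigenline. Here hyperbolic means having an eigenvalue of absolute value greater than $1$. Indeed, $W_0\ne0$ excludes an invariant line or pair of lines. An irreducible group with bounded traces is bounded, by Burnside's theorem, so there is a hyperbolic element. The group then has no finite orbit on $\mathbb P^1(k)$. By B. H. Neumann's lemma, some group element moves the two eigenlines off themselves.

Choose a fundamental domain $\Omega_i\supset K$ for $\Gamma_i$ in $S$ that is a finite union of cosets $Ky$. Define $F_i(y\gamma)=\pi_i(\gamma)$ for $y\in\Omega_i$ and $\gamma\in\Gamma_i$. Then $F_i$ is left $K$-invariant, and
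$$c_i(h,y)=F_i(hy)F_i(y)^{-1}$$
is a cocycle on $S\times X_i$. For $\|h\|\le p^n$, its value is the image of a word of length $O(n)$.

A *state* is a triple $\omega=(x_1,x_2,g')\in S\times S\times\mathrm{SL}_2(\mathbb A)$. In infinitesimal type we require $g'\equiv x_1^{-1}x_2\pmod\varepsilon$. The state lies over $x=(x_1,x_2)\Gamma$. Put
$$h\omega=(hx_1,hx_2,g'),\qquad M(\omega)=F_1(x_1)\,g'\,F_2(x_2)^{-1},\qquad\Phi(\omega)=\log\|M(\omega)\|.$$
Thus $M(h\omega)=c_1(h,x_1)M(\omega)c_2(h,x_2)^{-1}$. Replacing $\omega$ by $(x_1\gamma_1,x_2\gamma_2,\pi_1(\gamma_1)^{-1}g'\pi_2(\gamma_2))$ does not change $M(h\omega)$. So we can always arrange $x_i\in\Omega_i$.

Fix a nonprincipal ultrafilter on $\mathbb N$. "Almost all $j$" refers to this ultrafilter. The *ultralimit* of algebraically closed valued fields is the ring of bounded sequences modulo those whose absolute values tend to zero along the ultrafilter. It is a complete algebraically closed valued field, possibly of positive characteristic. Points of $\mathcal V$ with bounded coordinates have an ultralimit over it. In infinitesimal type, ultralimits are taken in the compact unit sphere of $T_\rho\mathcal V$.

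### Drift at infinity

**Lemma 5.1.** *Let $\pi$ be admissible. For every large $n$ there is $L$ such that*
$$\Phi(\omega)\ge L\quad\Longrightarrow\quad\int\Phi(h\omega)\,d\mu_n(h)\ge\Phi(\omega)+1.$$
*If $\pi$ is the ultralimit of $\pi^{(j)}$, then $n,L$ can be chosen to work for almost all $\pi^{(j)}$. The implication also holds for the pair $(\pi_i,\pi_i)$ on $\Gamma_i\times\Gamma_i$, provided in field type that $\pi_i$ is unbounded.*

*Proof. Infinitesimal type.* Let $y_i\in\Omega_i$ represent $x_i\Gamma_i$, and write $M(\omega)=y_1^{-1}(1+\varepsilon w)y_2$. Then $w\in\mathfrak{sl}_2(\mathbb Q_p)$ and $\Phi=\log^+\|w\|+O(1)$. An element $h$ with $\|h\|\le p^n$ changes $w$ to $\operatorname{Ad}(h)w+O_n(1)$. All assertions follow from (2.5), uniformly in $v$.

*Field type.* Fix $i$ and write $c=c_i$. By Kingman's theorem, $n^{-1}\log\|c(h,x)\|$ converges almost surely along the walk to a constant $\lambda_i\ge0$. This holds for every $x\in X_i$, because the law of the process depends only on the open orbit $Kx$.

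If $\pi_i$ is unbounded, then $\lambda_i>0$. To see this, start the walk at $K\in K\backslash S$ and observe it at its returns to $K\Gamma_i$. The return times have finite mean, since $K\backslash X_i$ is finite. At these times $c$ is the image of an i.i.d. walk whose support generates $\Gamma_i$ as a semigroup.

The group $\mathrm{SL}_2(k)$ acts on hyperbolic $3$-space or on its Bruhat–Tits $\mathbb R$-tree, with displacement proportional to $\log\|\cdot\|$ up to a bounded error. On any Gromov hyperbolic space, a discrete random walk escapes linearly if the semigroup generated by its support contains two loxodromics with disjoint fixed points [Go, Thm. 1.1]. So $\lambda_i>0$.

We next show that, uniformly in $x$ and in unit vectors $v\in k^2$,
$$\int\log\|c(h,x)v\|\,d\mu_n(h)\ge\lambda_in-o(n). \tag{5.1}$$
For $A,B\in\mathrm{SL}_2(k)$, computing in a bounded basis that starts with $v$ gives
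$$\|BA^{-1}\|\ll\|Av\|\,\|B\|+\|A\|\,\|Bv\|.$$
Take $A=c(h,x)$ and $B=c(h',x)$ with $h,h'$ independent of law $\mu_n$. Then $BA^{-1}=c(h'h^{-1},hx)$. If $x$ is Haar-random, then $hx$ is Haar-random and independent of $(h,h')$, and $h'h^{-1}$ has law $\mu_{2n}$. So $n^{-1}\log\|BA^{-1}\|\to2\lambda_i$ in probability. As before, this follows for each fixed $x$.

For $\eta>0$, let $q$ be the probability that $\|Av\|\le p^{(\lambda_i-2\eta)n}$ and $\|A\|\le p^{(\lambda_i+\eta)n}$. With probability at least $q^2$ we have $\|BA^{-1}\|\ll p^{(2\lambda_i-\eta)n}$. Hence $q\to0$ uniformly in $v$. Since always $\log\|Av\|\ge-O(n)$, (5.1) follows.

As $\lambda_1+\lambda_2>0$, for every large $n$ we have
$$\sum_{i=1,2}\ \inf_{x,\ \|v\|=1}\int\log\|c_i(h,x)v\|\,d\mu_n(h)>2. \tag{5.2}$$
This inequality involves finitely many words. It holds for almost all $\pi^{(j)}$, as one sees by taking ultralimits of nearly minimizing vectors.

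A matrix $M$ of determinant one is within $\|M\|^{-1}$ of a rank one matrix $vw^{\mathsf T}$. Moreover $\|c_1vw^{\mathsf T}c_2^{-1}\|=\|c_1v\|\,\|c_2w^\perp\|$, where $w^\perp=(w_2,-w_1)^{\mathsf T}$. So (5.2) gives the lemma once $L$ is large in terms of $n$ and a bound for the coordinates of $\pi$. ∎

### Rigidity

**Lemma 5.2.** *Let $\pi$ be admissible. If $\Phi$ is bounded on the $S$-orbit of a state over $x$, then $x\in Y$.*

*Proof.* Put
$$\Delta_{ij}(b,b')=\sup_{y\in S}\|F_i(y)\,b'\,F_j(yb)^{-1}\|.$$
Finiteness of these quantities is preserved by composition and inversion, and $\Delta_{ii}(\gamma,\pi_i(\gamma))=1$. The hypothesis says that $\Delta_{12}(g,g')<\infty$, where $g=x_1^{-1}x_2$. In field type it follows that both $\pi_i$ are unbounded.

Suppose $x\notin Y$. Let $\Sigma$ be the group of pairs $(b,b')\in S\times\mathrm{SL}_2(\mathbb A)$ with $\Delta_{11}(b,b')<\infty$, where $b'\equiv b\pmod\varepsilon$ in infinitesimal type. Its projection $\Sigma_0\subset S$ contains the incommensurable lattices $\Gamma_1$ and $g\Gamma_2g^{-1}$, so it is not discrete. The Lie algebra of its closure is nonzero and is normalized by the Zariski dense group $\Gamma_1$. So the closure is open and unbounded, and hence equals $S$.

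Apply Lemma 5.1 to $(\pi_1,\pi_1)$. From a state with $\Phi\ge L$ one can increase $\Phi$ by $1$, and then repeat. So on a bounded orbit $\Phi<L$. This gives the *uniform* bound
$$\Delta_{11}\le p^L\quad\text{on }\Sigma.$$

Let $(b_j,b_j')\in\Sigma$ with $b_j\to1$. For each fixed $\gamma\in\Gamma_1$ we have $F_1(\gamma b_j)=\pi_1(\gamma)$ for large $j$. Hence
$$\|\pi_1(\gamma)\,b_j'\,\pi_1(\gamma)^{-1}\|\le p^L\quad\text{for large }j.$$
Apply this to the positive and negative powers of a hyperbolic $A\in\pi_1(\Gamma_1)$. It follows that the off-diagonal entries of $b_j'$ in an eigenbasis of $A$ tend to zero. In infinitesimal type the same argument applies to $A=\pi_1(s_1)$ and $A=\pi_1(s_2)$, which are diagonalizable over $\mathbb A$.

Using two such matrices whose common centralizer is scalar, we see that $b_j'$ approaches the scalars. Since $\det b_j'=1$, it approaches $\{\pm1\}$. Thus $b\mapsto\pm b'$ is a well-defined continuous homomorphism on $\Sigma_0$. By completeness it extends to a continuous homomorphism
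$$\phi:S\to\mathrm{SL}_2(\mathbb A)/\{\pm1\}$$
which agrees with $\pi_1$ on $\Gamma_1$. By symmetry, $\pi_2$ also extends.

*Field type.* The image of $\phi$ is Zariski dense. By the Borel–Tits theorem [BT, Thm. A], a homomorphism $\mathrm{SL}_2(\mathbb Q_p)\to\mathrm{PGL}_2(k)$ with Zariski dense image is conjugate to one induced by a field embedding $\sigma:\mathbb Q_p\to k$. Restricting to $\{u_r\}$ shows that $\sigma$ is continuous, so $|\sigma(\cdot)|=|\cdot|_p^s$ with $s>0$. The embeddings for $\pi_1$ and $\pi_2$ agree on $\mathbb Q$, hence everywhere. So $\pi$ is standard, a contradiction.

*Infinitesimal type.* Here $\phi(b)=\pm(1+\varepsilon z(b))b$ for a continuous cocycle $z:S\to\mathfrak{sl}_2(\mathbb Q_p)$. Continuous homomorphisms of $p$-adic Lie groups are analytic. By Whitehead's lemma, after subtracting a coboundary, $z$ vanishes near $1$. For unipotent $u$ and large $N$,
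$$0=z(u^{p^N})=\sum_{0\le l<p^N}\operatorname{Ad}(u)^l\,z(u).$$
The operator on the right has the single eigenvalue $p^N$, so $z(u)=0$. Unipotents generate $S$, so $z=0$.

Thus each $\pi_i$ is the conjugate of $\rho_i$ by some $1+\varepsilon w_i$ with $w_i\in\mathfrak{sl}_2(\mathbb Q_p)$. Since $\pi_i(s_1)$ is diagonal, $w_i$ is diagonal. Since $\pi_i(s_2)_{12}$ is fixed, $w_i=0$. So $v=0$, a contradiction. ∎

### Exponential transience

We call a family $\mathcal C$ *good* in either of two cases:

* $\mathcal C$ is the family of all admissible points of infinitesimal type;
* $\mathcal C$ consists of points of $\mathcal V$ over algebraically closed valued fields, with uniformly bounded coordinates, and every ultralimit of its members is admissible.

**Proposition 5.3.** *For every good family $\mathcal C$ there are $C,c>0$ such that, for all $\pi\in\mathcal C$, all $n$, and all states $\omega$ over points $x\notin Y$,*
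$$\mu_n\{h:\Phi(h\omega)\le\Phi(\omega),\ D(hx)=D(x)\}\le Cp^{-cn}.$$

*Proof.* Otherwise choose $\pi^{(j)}\in\mathcal C$ violating the bound with $C=j$ and $c=1/j$. Let $\pi$ be the ultralimit. We find constants that work for almost all $j$.

Let $\mathcal P$ denote averaging over $\mu_{n_0}$. By Lemma 5.1, (2.5) and (2.7), we can choose $n_0$ and $L$ so that, for almost all $j$, the function $\Phi_+=\max(\Phi,L)$ satisfies
$$\mathcal P\Phi_+-\Phi_+\ge\mathbf 1_{\Phi\ge L},\qquad\mathcal PD-D\le-1+(2n_0+1)\mathbf 1_{D\le L}.$$

We claim there is $N$ such that, for almost all $j$, every state with $D\le L$ can be moved into $\{\Phi\ge L\}$ by some $h$ with $\|h\|\le p^N$. If not, there are states $\omega_j$ with $D\le L$ such that $\Phi(h\omega_j)<L$ for $\|h\|\le p^{N_j}$, where $N_j\to\infty$ along the ultrafilter. Put their first two coordinates in $\Omega_1\times\Omega_2$. Their third coordinates are then bounded. The ultralimit is a state for $\pi$, over a point outside $Y$, with $\Phi\le L$ on its whole orbit. This contradicts Lemma 5.2.

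Consequently $\mathcal P^N\mathbf 1_{\Phi\ge L}\ge\eta\,\mathbf 1_{D\le L}$ for some $\eta>0$ independent of $j$. On states over $X\setminus Y$, put
$$\Psi=B\,\mathcal P^N\Phi_+-D,\qquad B=(2n_0+1)/\eta.$$
Then $\mathcal P\Psi-\Psi\ge1$. Also $\Psi=B\Phi-D+O(1)$, so $\Psi$ has bounded increments along the walk. These bounds are uniform for almost all $j$.

On the event in the proposition, $\Psi(h\omega)\le\Psi(\omega)+O(1)$. Azuma's inequality bounds its probability by $Cp^{-cn}$ for almost all $j$, a contradiction. ∎

## 6. Proof of Theorem 1

By Proposition 4.1 it suffices to prove NR($\theta$).

Fix $x\notin Y$, $n\ge1$ and $m>D(x)$. Lift $x$ to $(x_1,x_2)\in\Omega_1\times\Omega_2$. Put $g=x_1^{-1}x_2$, which lies in a fixed compact set. Let $\Lambda$ be the set of $\gamma=(\gamma_1,\gamma_2)\in\Gamma$ such that
$$(hx_1,hx_2)\in KG_m\,(x_1\gamma_1,x_2\gamma_2)\quad\text{for some }\|h\|\le p^n.$$
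These elements have word length $O(n)$. Define
$$P_\gamma(\pi,g')=\pi_1(\gamma_1)\,g'\,\pi_2(\gamma_2)^{-1}-g'.$$
Its entries are integer polynomials of degree $O(n)$ with coefficients of size $e^{O(n)}$. Eliminating $h$ from the definition of $\Lambda$ gives
$$\|P_\gamma(\rho,g)\|\ll p^{-m}\qquad(\gamma\in\Lambda). \tag{6.1}$$

If $h\in\mathcal R(x,m)$ corresponds to $\gamma\in\Lambda$, then $D(hx)=D(x)$, because $m>D(x)$. Also $M(h\omega)=g'+P_\gamma(\pi,g')$ for $\omega=(x_1,x_2,g')$. Proposition 5.3 therefore gives the following.

**Criterion.** *Let $\mathcal C$ be good. Suppose there are $\pi\in\mathcal C$ and a state $(x_1,x_2,g')$ with $\|g'+P_\gamma(\pi,g')\|\le\|g'\|$ for all $\gamma\in\Lambda$. Then $\mu_n(\mathcal R(x,m))\le Cp^{-cn}$, with constants depending only on $\Gamma$ and $\mathcal C$.*

In particular, the criterion applies if $P_\gamma(\pi,g')=0$ for all $\gamma\in\Lambda$.

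We also need to recover coordinates from traces. Work in characteristic zero with $W_0(\pi)\ne0$, and write $A_1=\pi_i(s_1)=\operatorname{diag}(\lambda,\lambda^{-1})$ and $A_2=\pi_i(s_2)$. Then $\lambda\ne\lambda^{-1}$ and $(A_2)_{12}(A_2)_{21}\ne0$. The diagonal entries of a matrix $B$ are determined by $\operatorname{tr}B$ and $\operatorname{tr}A_1B$. Its other two entries are then determined by the diagonal entries of $A_2B$. Hence:

> (∗) Where $W_0\neq0$, the coordinates of $\pi$ are fixed rational functions, with nonvanishing denominators, of the two eigenvalues $\lambda$ and the traces $t_1,\dots,t_k$ of the words of length at most $3$ under $\pi_1$ and $\pi_2$.

### 6.1. Algebraic traces: NR(1)

By (∗), the coordinates of $\rho$ lie in a number field $E\subset\mathbb Q_p$. Let $\Gamma'<\Gamma_1$ be the finite index subgroup generated by squares. Let $E'$ be its trace field, and let $v_0$ be the place given by $E'\subset\mathbb Q_p$. The $E'$-span of $\Gamma'$ is a quaternion algebra $\mathcal B$.

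There is a place $v\ne v_0$ of $E'$ at which $\Gamma'$ is unbounded. This is the usual arithmeticity argument. If there were no such place, $E'$ would be totally real and $\mathcal B$ totally definite. Being finitely generated, $\Gamma'$ would have a finite index subgroup that is integral at all finite places other than $v_0$. That subgroup would lie in an arithmetic lattice of $\mathcal B^1(E'_{v_0})=S$, so $\Gamma_1$ would be arithmetic.

Extend $|\cdot|_v$ to $\overline E$, and let $\pi$ be $\rho$ regarded over this valued field. The family $\{\pi\}$ is good. Indeed, its ultralimit is unbounded and has $W_0\ne0$. If it were standard, $|\cdot|_v$ would be a power of $|\cdot|_{v_0}$ on $E'$.

The equations $P_\gamma(\rho,g')=0$, $\gamma\in\Lambda$, are linear in the four entries of $g'$. Their coefficients lie in $E$ and have logarithmic height $O(n)$. By Liouville's inequality, every nonzero minor has $p$-adic absolute value at least $p^{-O(n)}$. By (6.1) and Cramer's rule, there is an exact solution over $\mathbb Q_p$ within $p^{-m+O(n)}$ of $g$.

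For $m\ge Cn$ this solution is invertible. The solution space is defined over $E$, so after scaling it contains some $g'\in\mathrm{SL}_2(\overline E)$. The criterion gives NR(1).

### 6.2. A transcendental trace: NR($\theta$) for some $\theta$

**Lemma 6.1.** *Suppose some element of $\Gamma_1$ or $\Gamma_2$ has transcendental trace. Then there are a good family $\mathcal C$ and an integer polynomial $W$, with $W(\rho)\ne0$, with the following property. Every $\pi\in\mathcal V(\overline{\mathbb Q})$ with $W(\pi)\ne0$ belongs to $\mathcal C$ for some absolute value on $\overline{\mathbb Q}$.*

*Proof.* Thom [Th] proved that there are nontrivial words in two letters whose values on $\mathrm{SU}(2)^2$ are uniformly as close to $1$ as we wish. Take such a word $w$ in $s_1,s_2$ for which
$$T_0(\pi)=\operatorname{tr}\pi_1(w^2)-2$$
has modulus at most $1/4$ whenever $\pi_1$ is unitary. Note that $T_0(\rho)\ne0$. Put $T_l=T_0t_l$ for $1\le l\le k$.

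Write $\lg=\log_2$. For $\pi$ over a valued field with $W_0(\pi)\ne0$, define
$$N(\pi)=\lg\max\big(1,|2|,\|\pi\|,|W_0(\pi)|^{-1}\big),\qquad\tau(\pi)=\lg^+\Big(\max(1,|2|)\max_{0\le l\le k}|T_l(\pi)|\Big).$$

If both $\pi_i$ are bounded, then $\tau(\pi)=0$. In the non-archimedean case this holds because all traces have absolute value at most $1$. In the archimedean case both groups are conjugate into $\mathrm{SU}(2)$, so all $T_l$ have modulus at most $1/2$.

For a nonzero integer polynomial $P$, let $\ell(P)=1+\deg P+\lg\|P\|_1$, where $\|P\|_1$ is the sum of the moduli of the coefficients. Then
$$\lg|P(\pi)|\le\ell(P)N(\pi). \tag{6.2}$$
In particular $\tau\le C_2N$ for a constant $C_2$.

Now let $\pi$ be defined over a number field, with $W_0T_0(\pi)\ne0$. Let $\sum_v$ denote the sum over its places, weighted as in the absolute Weil height. The product formula gives
$$\sum_v\tau_v\ge\sum_v\big(\lg^+|2|_v+\lg|T_0|_v\big)=1.$$
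Each $t_l=T_l/T_0$ has height $O(\sum_v\tau_v)$. By (∗), so do the coordinates of $\pi$, and hence so does $W_0(\pi)^{-1}$. Thus
$$\sum_vN_v\le C_1\sum_v\tau_v, \tag{6.3}$$
where $C_1$ is independent of $\pi$ and of the number field.

We next construct a polynomial that is very small at $\rho$. Let $t(\pi)$ be the square of the trace of the given element, multiplied by a power of $p$ so that $t(\rho)\in\mathbb Z_p$. Apply the pigeonhole principle to the $2^{d^2}$ polynomials in $t$ of degree less than $d$ with integer coefficients in $[0,2^d)$. It gives a nonzero difference $Q$ with
$$\lg|Q(\rho)|_p\le-d^2+O(1),\qquad q:=\ell(Q)=O(d).$$
By transcendence, $Q(\rho)\ne0$. Fix $d$ so large that
$$\lg|Q(\rho)|_p<-16\,C_1^2C_2\,\tau(\rho)\,q. \tag{6.4}$$

Put $W=W_0T_0Q$. Let $\mathcal C$ consist of the points $\pi\in\mathcal V(\overline{\mathbb Q})$ with $W(\pi)\neq0$, each equipped with an absolute value for which
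$$N(\pi)=1,\qquad\tau(\pi)+\frac{\lg|Q(\pi)|}{4C_1q}\ge\frac1{2C_1}. \tag{6.5}$$

*Every algebraic $\pi$ with $W(\pi)\ne0$ occurs in $\mathcal C$.* By (6.3) and the product formula for $Q(\pi)$, some place $v$ satisfies
$$\tau_v+\frac{\lg|Q(\pi)|_v}{4C_1q}>\frac{N_v}{2C_1}.$$
By (6.2), $N_v>0$. If $v$ is archimedean, then $N_v\ge1$. So $|\cdot|_v^{1/N_v}$ is an absolute value, and it satisfies (6.5) by homogeneity.

*The family $\mathcal C$ is good.* Its members have coordinates bounded by $2$ and $|W_0|\ge1/2$. By (6.2) and (6.5), they satisfy
$$\tau(\pi)\ge\frac1{4C_1},\qquad\lg|Q(\pi)|\ge-4C_1C_2q.$$
All these inequalities pass to an ultralimit $\pi$. Since $\tau(\pi)>0$, it is unbounded. If it were standard with exponent $s$, we would have $\tau(\pi)=s\tau(\rho)$ and $\lg|Q(\pi)|=s\lg|Q(\rho)|_p$. The two displayed inequalities would then contradict (6.4). ∎

Consider the following system in the unknowns $(\pi,g',y)$:
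$$\pi\in\mathcal V,\qquad\det g'=1,\qquad yW(\pi)=1,\qquad P_\gamma(\pi,g')=0\quad(\gamma\in\Lambda).$$
It consists of integer polynomials $f_j$ in a fixed number $e$ of variables, of degree $O(n)$ and with coefficients of size $\exp O(n)$.

Suppose it has no solution over $\overline{\mathbb Q}$. The effective Nullstellensatz [Ko] states that polynomials of degree at most $\delta$ in $e$ variables with no common zero satisfy an identity $1=\sum q_jf_j$ with $\deg(q_jf_j)\le\max(3,\delta)^e$. This is a linear system of $O(n^{e^2})$ equations for the coefficients of the $q_j$. Cramer's rule gives an identity
$$b=\sum q_j'f_j,$$
where the $q_j'$ are integer polynomials of degree $O(n^e)$, and $b$ is a nonzero integer of size $\exp O(n^{e^2+1})$.

Evaluate at the bounded $p$-adic point $(\rho,g,W(\rho)^{-1})$. By (6.1),
$$p^{-O(n^{e^2+1})}\le|b|_p\le p^{-m+O(n^e)}.$$
So for $\theta=e^2+1$ and $m\ge Cn^\theta$, the system has a solution. Lemma 6.1 and the criterion give NR($\theta$).

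Together with §6.1, this proves the general estimate of Theorem 1 and case (1).

### 6.3. The exceptional set

Let $\mathcal E$ be the set of non-arithmetic $\rho\in\mathcal T_{d_1}\times\mathcal T_{d_2}$ for which NR(1) fails. We show that it has Hausdorff dimension zero. There are finitely many choices of $\mathcal V$, and we fix one.

Let $\rho\in\mathcal E$. Let $C_\rho,c_\rho$ be the constants in the criterion for the infinitesimal family at $\rho$. Since NR(1) fails, for every $J$ there are arbitrarily large $n$, together with $x\notin Y$ and $m>D(x)$, such that
$$m\ge(J+1)n,\qquad\mu_n(\mathcal R(x,m))>C_\rho\,p^{-c_\rho n}.$$
For large $n$, the point $z=(\rho,g)$ satisfies $\|P_\gamma(z)\|\le p^{-Jn}$ for $\gamma\in\Lambda$, by (6.1). We claim that these equations are transverse:
$$\max_{\gamma\in\Lambda}\|dP_\gamma(v)\|\ge\|v\|\qquad\text{for all }v=(v_\rho,v_g)\in T_z(\mathcal V\times\mathrm{SL}_2). \tag{6.6}$$

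By homogeneity and continuity we may assume $\|v_\rho\|=1$. Put $\pi=\rho+\varepsilon v_\rho$ and $g'=g+\varepsilon v_g$. Then $\|g'\|\ge\|v\|\geq 1$, and
$$P_\gamma(\pi,g')=P_\gamma(z)+\varepsilon\,dP_\gamma(v).$$
If (6.6) failed, the ultrametric inequality would give $\|g'+P_\gamma(\pi,g')\|\le\|g'\|$ for all $\gamma\in\Lambda$. The criterion would then contradict the choice of $x,n,m$. This proves (6.6).

Cover $\mathcal V(\mathbb Q_p)\times S$ by countably many product charts isomorphic to $\mathbb Z_p^e$, where $e$ is now its dimension. Choose them so that the matrix entries are power series with bounded coefficients. For fixed $\rho$, the element $g$ stays in a compact set. So we may take all the points $z$ above to lie in one chart.

The differentials at $z$ of the entries of the $P_\gamma$ generate a $\mathbb Z_p$-module of rank $e$. By Nakayama's lemma, $e$ of them already generate it. So (6.6) holds for these $e$ entries alone.

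In a fixed chart, let $Z(B,J,n)$ be the set of points $z$ for which there is an $e$-tuple $f$ of entries of polynomials $P_\gamma$, with words of length at most $Bn$, such that
$$\|f(z)\|\le p^{-Jn},\qquad\|df_z(v)\|\ge\|v\|/B\quad\text{for all }v\in\mathbb Q_p^e.$$
We have shown that $\mathcal E$ is contained in the union, over all charts and all integers $B$, of the projections of the sets
$$Z(B)=\bigcap_J\ \limsup_{n\to\infty}Z(B,J,n).$$

There is $B'$, independent of $J$ and $n$, such that there are at most $p^{B'n}$ tuples $f$, and their power series coefficients are bounded by $p^{B'n}$. Suppose $z,z'\in Z(B,J,n)$ have the same tuple and $\|z-z'\|<p^{-B'n}/B$. Then the linear term dominates in the Taylor expansion, so
$$\|z-z'\|\le B\,\|f(z)-f(z')\|\le Bp^{-Jn}.$$
Hence $Z(B,J,n)$ is covered by $p^{B''n}$ balls of radius $Bp^{-Jn}$, with $B''$ independent of $J$ and $n$.

It follows that $\limsup_nZ(B,J,n)$ has Hausdorff dimension at most $B''/J$, so $Z(B)$ has dimension zero. Dimension zero is preserved by Lipschitz maps and countable unions. Therefore $\dim_{\rm H}\mathcal E=0$. This proves case (2) and completes the proof of Theorem 1. ∎
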